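\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}

\title{\bf\Large Gaussian eigenvectors of random matrices on arbitrary graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

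\begin{document}
\maketitle

\begin{abstract}
We study symmetric matrices with independent, continuously distributed entries and a general stochastic variance profile. Examples include band matrices and independent weights on any connected $d$-regular graph with loops. We prove that, as the largest variance tends to zero, every eigenvector with eigenvalue in the semicircle spectrum and away from the origin is, at most sites, a slowly varying envelope times Gaussian white noise. The spectral edges are included. No expansion, girth or lattice structure is assumed, the degree may diverge arbitrarily slowly, and the eigenvectors may be localized. The proof uses neither a local law nor a comparison with GOE. It rests on the Kac--Rice formula and a sharp entropy inequality.
\end{abstract}

\section{Introduction}

Fix $0<\tau\le 1/4$, and let $V$ be a set of $N$ sites. Our results concern the following ensembles.

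\begin{definition}[Random matrix on a graph]\label{def}
Let $d\ge1$ and $s_*\ge\exp(-d^{1/20})$. Let $H=H^T\in\R^{V\times V}$ have entries $H_{xy}=\sqrt{(1+\delta_{xy})s_{xy}}\,\xi_{xy}$, where the following hold.
\begin{enumerate}
\item[(i)] The matrix $S=(s_{xy})$ is deterministic and symmetric, with $0\le s_{xy}\le 1/d$ and $|\sum_y s_{xy}-1|\le d^{-\tau}$.
\item[(ii)] We have $s_{xx}\ge s_*$ for all $x$, and the graph with edge set $\{xy:s_{xy}\ge s_*\}$ is connected.
\item[(iii)] The $\xi_{xy}$ are independent up to symmetry. Each has mean $0$, variance $1$, and a density bounded by $\tau^{-1}e^{-\tau t^2}$.
\end{enumerate}
\end{definition}

The basic example is a connected $d$-regular graph with a loop at each vertex, carrying independent weights of variance of order $1/d$. The graph may be complete, a sparse expander, a hypercube, a band in $\Z^\nu$, or a chain of such pieces joined by a few edges. Condition (i) is the usual hypothesis for the semicircle law, and (ii) is a very weak form of irreducibility.

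For mean-field matrices, eigenvectors are known to be asymptotically Gaussian. This was proved for Wigner matrices in \cite{KY,TV,BY}. For sparse matrices with degree at least $N^{\eps}$, it was proved in the bulk by Bourgade, Huang and Yau \cite{BHY}, and at the edge by He, Huang and Wang \cite{HHW}. The last paper computes the limit directly, which suggests that Gaussianity has a cause other than closeness to GOE. All these proofs start from a local law at nearly optimal scale and from delocalization.

On a general graph these inputs can be false. An eigenvector may be exponentially localized, and then it is nothing like an eigenvector of GOE. The physics literature nevertheless predicts a remnant of Berry's random wave conjecture \cite{Berry}. In a weakly disordered system, an eigenfunction should be the product of a smooth envelope, which depends on the geometry, and a Gaussian field, which does not; see \cite{FM,Mirlin}. We prove such a factorization for all the matrices of Definition \ref{def}.

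For $\psi\in\R^V$, define the \emph{envelope} and the \emph{normalized entries} by
\begin{equation}\label{envelope}
\theta_x=\sum_y s_{xy}\psi_y^2,\qquad z_x=\frac{\psi_x}{\sqrt{\theta_x}}.
\end{equation}
For a unit vector and $s_{xy}=1/N$, we recover the familiar $z_x=\sqrt N\psi_x$. A set $A\subset V$ is \emph{connected} if it is connected in the graph of (ii). Its boundary $\partial A$ consists of the $x\in A$ such that $s_{xy}>0$ for some $y\notin A$. An \emph{observable} on $A$ is a function $F:\R^A\to\R$ with
\[
|F(z)-F(z')|\le\frac1{|A|}\sum_{x\in A}1\wedge|z_x-z'_x|.
\]
Let $Z=(Z_x)_{x\in A}$ have i.i.d.\ standard Gaussian entries, and set
\[
\osc_A(\theta)=\frac1{|A|}\sum_{x,y\in A}s_{xy}\Big(1\wedge\Big|\log\frac{\theta_x}{\theta_y}\Big|\Big),\qquad
\Delta_{A,F}(\psi)=|F(z|_A)-\E F(Z)|+\osc_A(\theta).
\]
Our main result is the following.

\begin{theorem}[Universality of eigenvectors]\label{main}
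For every $\eps>0$ there are $\delta,d_0>0$, depending only on $\eps$ and $\tau$, such that the following holds for $d\ge d_0$. Let $A\subset V$ be connected and let $F$ be an observable on $A$. With probability at least
\begin{equation}\label{prob}
1-\Big(\frac N{s_*}\Big)^4\exp\Big(-\frac{\delta|A|}{1+|\partial A|}\Big),
\end{equation}
every eigenvector $\psi$ of $H$ with eigenvalue $\eps\le|\lambda|\le2+\delta$ has no zero entry and satisfies
\[
\Delta_{A,F}(\psi)\le\eps .
\]
For $A=V$, the probability is at least $1-e^{-\delta N/2}$.
\end{theorem}

\begin{remark}
(i) For $A=V$ there is no upper bound on $N$ in terms of $d$. The choice $F(z)=|A|^{-1}\sum_x\phi(z_x)$ gives the Porter--Thomas law for the empirical distribution of $z$. Since all observables are allowed, the theorem also gives asymptotic independence of the entries; see Corollary \ref{cor:edge}.

(ii) The origin has to be excluded. Take Gaussian weights on the complete bipartite graph with parts of sizes $d$ and $d+1$, and let $s_{xx}=\exp(-d^{1/20})$. There is an eigenvalue near $0$ whose eigenvector lives on the larger part, and $z_x\approx0$ on the smaller part.
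\end{remark}

We deduce Theorem \ref{main} from a result on Green functions at a fixed real energy, with general boundary conditions. Let $H_A$ be the restriction of $H$ to $A$. Vectors on $A$ are extended by zero.

\begin{theorem}[Green function at real energy]\label{green}
For every $\eps>0$ there are $\delta,d_0>0$, depending only on $\eps$ and $\tau$, such that the following holds for $d\ge d_0$. Let $A$ be connected, $n=|A|$, and $\partial A\subset B\subset A$. Suppose that $T\ge n/s_*$ and $|B|\log T\le\delta n$. Let $\Sigma$ be a deterministic symmetric matrix supported on $B\times B$ with $\|\Sigma\|\le T$, and let $j$ be a deterministic unit vector supported on $B$. For $\eps\le|E|\le2+\delta$, put
\[
f=(H_A+\Sigma-E)^{-1}j .
\]
Then for every observable $F$ on $A$,
\[
\P\big(f\text{ has no zero entry on }A,\ \|f\|\le T,\ \Delta_{A,F}(f)>\eps\big)\le e^{-\delta n}.
\]
\end{theorem}

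By the Kac--Rice formula, the density of $f$ is at most a determinant times the density of the vector $H_Af$, evaluated with $f$ held fixed. At exponential precision the determinant is given by the global semicircle law, which is our only spectral input. This yields a lower bound on the entropy of $f$. We show that the bound leaves no room: it can be met only by white noise with a locally constant envelope.

The difficulty is that the envelope is unknown and can vary over exponentially many scales. A nonconstant envelope costs entropy, but it also makes the eigenvalue equation easier to satisfy. At $|E|=2$ these two effects cancel to leading order. We reveal $f$ one site at a time, in decreasing order of magnitude, and compare the envelope with the conditional variance of the next entry. A ground state representation then reduces the problem to an explicit function of their ratio, given in \eqref{phi}. This function is nonnegative and vanishes only at $1$.

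The idea of deriving Gaussianity from the equality case of an entropy inequality is due to Backhausz and Szegedy \cite{BS}. Their inequality comes from counting regular graphs, and their argument uses the symmetries of the regular tree. Here the graph is fixed and need not have any symmetry. A Kac--Rice representation was recently used for the eigenvectors of the Rosenzweig--Porter model in \cite{FSS}. Our density estimates follow the method of Ball \cite{Ball}, as developed by Rudelson and Vershynin \cite{RV}.

We give three applications. The first concerns extremal eigenvectors, which were the subject of \cite{HHW}.

\begin{corollary}[Extremal eigenvectors]\label{cor:edge}
Let $N\to\infty$ and $d\ge(\log N)^3$. Let $\psi$ be an eigenvector for the largest eigenvalue of $H$. Then $\osc_V(\theta)\to0$ in probability, and $\psi$ can be coupled with i.i.d.\ standard Gaussians $(Z_x)$ so that
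\[
\frac1N\sum_{x\in V}\E\Big[1\wedge\Big|\frac{\psi_x}{\sqrt{\theta_x}}-Z_x\Big|\Big]\longrightarrow0 .
\]
The same holds for any measurably chosen eigenvector whose eigenvalue stays away from $0$.
\end{corollary}

On an expander the envelope is constant, and we obtain the classical form of the law.

\begin{corollary}[Expanders]\label{cor:exp}
Fix $\eps,\gamma>0$. Suppose that $\frac12\sum_{x,y}s_{xy}(\phi_x-\phi_y)^2\ge\gamma\|\phi\|^2$ whenever $\sum_x\phi_x=0$. There are $\delta,d_0>0$, depending only on $\eps,\gamma,\tau$, such that the following holds for $d\ge d_0$ and any observable $F$ on $V$. With probability at least $1-e^{-\delta N}$, every eigenvector $\psi$ with eigenvalue $\eps\le|\lambda|\le2+\delta$ admits a number $\sigma>0$ with $|F(\psi/\sigma)-\E F(Z)|\le\eps$.
\end{corollary}

For band matrices the law holds in every box that is somewhat larger than the band width.

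\begin{corollary}[Band matrices]\label{cor:band}
Fix $\nu\ge1$ and $\eps>0$. Let $V=(\Z/L\Z)^\nu$ and $s_{xy}=(2W+1)^{-\nu}\mathbf 1(|x-y|_\infty\le W)$, where $2W<L$. There are $C,\delta>0$ such that the following holds for $W\ge C$, with probability at least $1-1/L$. For every eigenvector with eigenvalue $\eps\le|\lambda|\le2+\delta$ and every cube $A$ of side at least $CW\log L$,
\[
\sup_{t\in\R}\Big|\frac{\#\{x\in A:z_x\le t\}}{|A|}-\P(\mathcal N(0,1)\le t)\Big|\le\eps .
\]
\end{corollary}

In one dimension, the bulk localization length is expected to be of order $W^2$. For $\log L\ll W\ll\sqrt L$, Corollary \ref{cor:band} therefore describes localized eigenvectors on scales far below that length, both in the core and in the exponentially small tails.

\begin{remark}
Our results do not contain those of \cite{HHW}. We need the entries to have densities, so unweighted adjacency matrices are not covered. We describe one eigenvector at a time, at all but a small fraction of the sites, rather than its projection on a prescribed direction. We make no claim about the $\ell^2$ mass of the exceptional sites, and we obtain no rate in $d$.
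\end{remark}

\subsection*{Other related results}
Quantitative eigenvector universality and Gumbel laws for Wigner matrices were obtained in \cite{BL,Osman}. For Erd\H{o}s--R\'enyi graphs of polylogarithmic degree, delocalization and bulk eigenvalue universality were proved in \cite{HK}. For random regular graphs, Gaussian waves of variance one were identified at the edge in \cite{HHY}, and the theorem of \cite{BS} was extended to other configuration models in \cite{DM}. A direct approach to eigenvalue universality through loop equations was developed in \cite{BH,HHXW}.

For one-dimensional band matrices, delocalization for $W\gg\sqrt L$ and localization for $W\ll\sqrt L$ were established for various models in \cite{YY,ER,Drogin}. See \cite{FYY} for general lattice profiles, \cite{YaYi} for the edge, and \cite{GR} for the critical window of Gaussian models. We know of no earlier result on the law of eigenvectors that holds on general graphs, or uniformly across the localization transition.

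\subsection*{Organization}
Section \ref{sec2} collects estimates on densities. Theorem \ref{green} is proved in Section \ref{sec3}, and Theorem \ref{main} in Section \ref{sec4}. Section \ref{sec5} contains the proofs of the corollaries.

\subsection*{Conventions}
The constants $c,C>0$ depend only on $\eps$ and $\tau$, unless indicated otherwise. Sums over $x,y$ run over ordered pairs. An \emph{edge} is an unordered pair $xy$ with $s_{xy}>0$, possibly a loop. We write $\mathbf 1_x$ for a coordinate vector, $h(\cdot)$ for differential entropy, and $D(\cdot\|\cdot)$ for relative entropy. Products of vectors are entrywise. We always take $d$ large enough that the row sums of $S$ lie in $[1/2,2]$.

\section{Preliminaries}\label{sec2}

We need two bounds on the density of a linear image of independent variables. The first always applies. The second is sharp at exponential order.

\begin{lemma}\label{density}
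Let $(\xi_e)$ be finitely many independent variables as in Definition \ref{def}(iii). Let $a_e\in\R^n$ be such that $\Gamma=\sum_ea_ea_e^T$ is invertible, and let $p$ be the density of $\sum_e\xi_ea_e$. The following bounds hold for almost all $\eta$, and for all $\eta$ if $p$ is continuous.
\begin{enumerate}
\item[(i)] We have $p(\eta)\le C^n(\det\Gamma)^{-1/2}\exp(-c\ip\eta{\Gamma^{-1}\eta})$.
\item[(ii)] Let $0<\beta\le1/4$. Suppose that $\ip k{a_e}^2\le\beta\ip k{\Gamma k}$ for all $e$ and all $k$ in a subspace of codimension at most $\beta n$. If $t\in\R^n$ satisfies $t_*:=\max_e|\ip t{a_e}|\le\beta$, then
\[
\log p(\eta)\le-\tfrac12\log\det(2\pi\Gamma)-\ip t\eta+\tfrac12(1+Ct_*)\ip t{\Gamma t}+\omega(\beta)n .
\]
Here $\omega$ depends only on $\tau$, and $\omega(\beta)\to0$ as $\beta\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By a linear change of variables, assume $\Gamma=1$. Put $t_e=\ip t{a_e}$ and $Y=\sum_e\xi_ea_e$. Tilt the law of each $\xi_e$ by $e^{t_e\xi_e}$, and let $\tilde p$ be the resulting density of $Y$. Then
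\begin{equation}\label{tilt}
p(\eta)=\tilde p(\eta)\,e^{-\ip t\eta}\prod_e\E e^{t_e\xi_e}.
\end{equation}
We have $0\le\log\E e^{t_e\xi_e}\le Ct_e^2$, and $\log\E e^{t_e\xi_e}\le t_e^2/2+C|t_e|^3$ if $|t_e|\le1$. The tilted density of $\xi_e$ is bounded by $m_e:=C\exp(Ct_e^2)$. Let $\phi_e$ be its characteristic function.

Fix $\kappa\in(0,1/2]$. Choose $e_1,\dots,e_l$ successively so that the squared distance of $a_{e_i}$ from the span of its predecessors exceeds $\kappa$, until this is no longer possible. Let $\Pi$ be the projection onto the orthogonal complement of their span. Then $c_e:=\|\Pi a_e\|^2\le\kappa$ and $\sum_ec_e=n-l$.

The vector $\Pi Y$ does not involve $\xi_{e_1},\dots,\xi_{e_l}$. Given the other variables, $(1-\Pi)Y$ has density at most $\prod_im_{e_i}\kappa^{-1/2}$. We bound the density of $\Pi Y$ by Fourier inversion and the geometric Brascamp--Lieb inequality \cite{Ball}. The latter states that
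\[
\int\prod_eG_e(\ip k{u_e})^{c_e}\,\dd k\le\prod_e\Big(\int G_e\Big)^{c_e}
\]
for $G_e\ge0$ and unit vectors $u_e$ with $\sum_ec_eu_eu_e^T=1$. Applying it on the range of $\Pi$, we obtain
\begin{equation}\label{BLbound}
\tilde p\le\prod_{i\le l}\frac{m_{e_i}}{\sqrt\kappa}\prod_{e:c_e>0}I_e^{c_e},\qquad
I_e=\frac1{2\pi}\int_\R|\phi_e(\sqrt{c_e}\,k)|^{1/c_e}\,\dd k .
\end{equation}

For (i), take $\kappa=1/2$. The sharp Hausdorff--Young inequality \cite{Beckner} gives $(2\pi)^{-1}\int|\phi_e|^q\le2m_e/\sqrt q$ for $q\ge2$. Hence $I_e\le2m_e$, and $p(\eta)\le C^n\exp(-\ip t\eta+C\|t\|^2)$. Now choose $t=c\eta$.

For (ii), take $\kappa=\sqrt\beta$. If $P$ projects onto the orthogonal complement of the given subspace, then $\|a_e\|^2\le\beta+\|Pa_e\|^2$ and $\sum_e\|Pa_e\|^2\le\beta n$. Thus $l\le2\sqrt\beta\,n$, and the first product in \eqref{BLbound} is at most $\exp(C\sqrt\beta\,n\log(1/\beta))$.

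The tilted laws have uniformly bounded densities and third moments, and their variances are $1+O(\beta)$. In particular $|\phi_e(k)|\le\exp(-c(1\wedge k^2))$ and $\int|\phi_e|^2\le C$. The region $\sqrt{c_e}|k|>1$ therefore contributes at most $Cc_e^{-1/2}e^{-c/c_e}$ to $I_e$. On the complementary region we use Taylor expansion and dominated convergence. This gives $I_e\to(2\pi)^{-1/2}$ as $\beta\to0$, uniformly in $e$. Inserting this in \eqref{BLbound} and \eqref{tilt} proves (ii).
\end{proof}

In the rest of this section we use the notation of Theorem \ref{green}, and all sites belong to $A$. Suppose that a deterministic set of edges, none of them loops, has been declared \emph{frozen}. The other edges are \emph{free}. Write $H_A=H'+H^\circ$ for the decomposition into free and frozen parts. Let $\xi^\circ$ be the family of frozen variables, and let $S'$ be obtained from $S|_{A\times A}$ by setting the frozen entries to zero.

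For a deterministic $f\in\R^A$ with no zero entry, put
\[
\theta'=S'f^2,\qquad z'=f/\sqrt{\theta'},\qquad M=\diag(z')\,S'\diag(z').
\]
Then $H'f=\sum_{e\text{ free}}\xi_ea_e$, where $a_{xy}=\sqrt{s_{xy}}(f_y\mathbf 1_x+f_x\mathbf 1_y)$ for $x\ne y$ and $a_{xx}=\sqrt{2s_{xx}}f_x\mathbf 1_x$. Denote the density of this vector by $p_f$ and its covariance by $\Gamma_f$. We have
\begin{equation}\label{cov}
\ip k{\Gamma_fk}=\frac12\sum_{x,y}s'_{xy}(k_xf_y+k_yf_x)^2=\sum_xk_x^2\theta'_x+\ip{kf}{S'(kf)}\le2\sum_xk_x^2\theta'_x .
\end{equation}
Note also that $(z'_x)^2\le1/s_*$.

\begin{lemma}\label{detcov}
We have $\tr M^2\le2nd^{-1/3}+2\#\{x:(z'_x)^2>d^{1/3}\}$, and
\[
\log\det\Gamma_f\ge\sum_x\log\theta'_x-C\log(1/s_*)\tr M^2 .
\]
\end{lemma}

\begin{proof}
If $(z'_x)^2$ and $(z'_y)^2$ are at most $d^{1/3}$, then $M_{xy}^2\le d^{-1/3}s_{xy}$. Moreover, every row satisfies
\[
\sum_yM_{xy}^2=\sum_y\frac{s'_{xy}f_y^2}{\theta'_x}\,\frac{s'_{xy}f_x^2}{\theta'_y}\le1 .
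\]
This proves the first claim.

By \eqref{cov}, $\Gamma_f=\diag(\theta')^{1/2}(1+M)\diag(\theta')^{1/2}$. Keeping only the loops, and using $\|S'\|\le2$, we find
\[
\ip k{(1+M)k}\ge2s_*\|z'k\|^2\ge s_*|\ip k{Mk}| .
\]
So every eigenvalue $\lambda$ of $M$ satisfies $1+\lambda\ge s_*/2$, and hence $\log(1+\lambda)\ge\lambda-C\log(1/s_*)\lambda^2$. Sum over the eigenvalues and use $\tr M\ge0$.
\end{proof}

\begin{lemma}[Kac--Rice bound]\label{KR}
Suppose that the densities of the $\xi_{xx}$ are continuous, and let $f=(H_A+\Sigma-E)^{-1}j$. Restrict the law of $(f,\xi^\circ)$ to the event that $f$ has no zero entry and $|\det(H_A+\Sigma-E)|\le D_0$. With respect to the product of Lebesgue measure and the law of $\xi^\circ$, this measure has density at most
\begin{equation}\label{eta}
D_0\,p_f(\eta),\qquad\text{where}\quad\eta=j+(E-\Sigma-H^\circ)f .
\end{equation}
Each $p_f$ is continuous.
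\end{lemma}

\begin{proof}
Condition on all off-diagonal entries. The equation for $f$ can be solved uniquely for the diagonal:
\[
H_{xx}=f_x^{-1}\Big(\eta_x-\sum_{y\ne x}H'_{xy}f_y\Big).
\]
Differentiating $(H_A+\Sigma-E)f=j$ shows that the map $f\mapsto(H_{xx})_x$ has Jacobian $|\det(H_A+\Sigma-E)|/\prod_x|f_x|$. Let $\pi_x$ be the density of $H_{xx}$. Changing variables and averaging over the free off-diagonal entries bounds the density by
\[
D_0\,\E\prod_x\frac1{|f_x|}\,\pi_x\Big(f_x^{-1}\Big(\eta_x-\sum_{y\ne x}H'_{xy}f_y\Big)\Big).
\]
The expectation equals $p_f(\eta)$. It is continuous in $\eta$ by dominated convergence.
\end{proof}

\section{Proof of Theorem \ref{green}}\label{sec3}

We may assume that the densities are continuous. Indeed, convolving with a narrow uniform law and rescaling approximates each law in total variation, and preserves Definition \ref{def} with $\tau/2$ in place of $\tau$.

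Suppose that the theorem fails for some $\eps$. Then there is a sequence of counterexamples with $\delta\to0$ and $d\ge1/\delta$. All limits in this section are taken along this sequence, and all sites belong to $A$. We have $n\to\infty$ and $|B|\log(1/s_*)\le\delta n$. Passing to a subsequence, we may assume that $E$ converges, and that one of the three events
\begin{equation}\label{bad}
F(z)>\E F(Z)+\eps/2,\qquad F(z)<\E F(Z)-\eps/2,\qquad\osc_A(\theta)>\eps/2,
\end{equation}
intersected with $\{\|f\|\le T,\ f\text{ has no zero entry}\}$, has probability $e^{-o(n)}$. Call this intersection $\mathcal B$. Here $\theta$ and $z$ are computed from $f$.

We shall shrink $\mathcal B$ several times, always keeping its probability $e^{-o(n)}$. We then show that the conditional law of $f$ contradicts \eqref{bad}.

\subsection{The determinant}

\begin{lemma}\label{det}
For every fixed $\kappa>0$ there is $c_\kappa>0$ such that eventually, with probability at least $1-e^{-c_\kappa n}$,
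\[
\tr H_A^2\le Cn\qquad\text{and}\qquad\log|\det(H_A+\Sigma-E)|\le n\Big(\frac{E^2}4-\frac12+\kappa\Big).
\]
\end{lemma}

\begin{proof}
The first bound follows from $\E\exp(c\tr H_A^2)\le e^{Cn}$.

For fixed $L\ge10$, put $\phi(t)=\frac12\log((t-E)^2+L^{-2})$ and $\phi_L=\phi\wedge\log L$. The variances in $H_A$ tend uniformly to zero. Their row sums are bounded, and equal $1+o(1)$ outside $B$. Wigner's moment computation therefore shows that the mean spectral distribution of $H_A$ converges to the semicircle law $\varrho$; see also \cite{GNT}.

The function $\phi_L$ has bounded variation. By interlacing, changing one row and column changes $\tr\phi_L(H_A)$ by $O_L(1)$, and adding $\Sigma$ changes it by $O_L(|B|)$. The bounded differences inequality gives
\[
\tr\phi_L(H_A+\Sigma)\le n\int\phi\,\dd\varrho+\kappa n/3
\]
outside an event of exponentially small probability.

Next, $0\le\phi(t)-\phi_L(t)\le Ct^2/L^2$. By interlacing, after removing $2|B|$ eigenvalues of $H_A+\Sigma$, the squares of the others sum to at most $2\tr H_A^2$. The removed eigenvalues are $O(T)$. Hence
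\[
\tr(\phi-\phi_L)(H_A+\Sigma)\le Cn/L^2+C|B|\log T .
\]
Finally, $\int\log|t-E|\,\dd\varrho(t)=E^2/4-1/2$ for $|E|\le2$, and the limit of $E$ lies in $[-2,2]$. It remains to choose $L$ large.
\end{proof}

Letting $\kappa\to0$ slowly, we may shrink $\mathcal B$ so that on $\mathcal B$ we have $\tr H_A^2\le Cn$ and
\begin{equation}\label{D0}
|\det(H_A+\Sigma-E)|\le D_0,\qquad\log D_0=n(E^2/4-1/2)+o(n).
\end{equation}
Put $\ell_x=\log f_x^2$. On $\mathcal B$ we have $c/T\le\|f\|\le T$, and therefore $|\max_x\ell_x|\le C\log T\le n$.

\subsection{An a priori bound}
For $k\in\R^A$, write $\|\nabla k\|_1=\sum_{x,y}s_{xy}|k_x-k_y|$. Let $\mathcal K(a)$ be the set of $k\in\Z^A$ with $\|\nabla k\|_1\le an$ and $|\max_xk_x|\le2n$. The next lemma says that slowly varying envelopes have little entropy.

\begin{lemma}\label{count}
Uniformly in $a>0$, we have $\log|\mathcal K(a)|\le C\sqrt a\,n+o(n)$.
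\end{lemma}

\begin{proof}
Let $U_0$ contain each site independently with probability $q=d^{-1/2}$, and put $m_x=\sum_{y\in U_0}s_{xy}$. For $x\notin B$, Chebyshev's inequality gives $\P(m_x<q/4)\le32q$. Let
\[
U=U_0\cup B\cup\{x:m_x<q/4\}.
\]
For $x\notin U$, choose $y(x)\in U_0$ with probabilities $s_{xy}/m_x$. Then $\P(x\notin U,\ y(x)=y)\le4s_{xy}$. So for each $k\in\mathcal K(a)$, with probability at least $1/2$,
\[
|U|\le m:=4(33qn+|B|)\qquad\text{and}\qquad\sum_{x\notin U}|k_x-k_{y(x)}|\le16an .
\]
Fix a choice of $U$ and $y(\cdot)$ that works for at least half of $\mathcal K(a)$.

Take a spanning tree of $A$ whose edges have $s_{xy}\ge s_*$. List the elements $y_1,y_2,\dots$ of $U$ in the order in which a depth-first traversal first visits them. Then $\sum_i|k_{y_{i+1}}-k_{y_i}|\le an/s_*$. The vector $k$ is determined by these increments, the differences $k_x-k_{y(x)}$, and $\max_xk_x$.

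For any $\beta>0$, the number of points of $\Z^i$ with $\ell^1$ norm at most $L$ is at most $e^{\beta L}(1+2/\beta)^i$. Use $\beta=a^{-1/2}$ for the differences and $\beta=s_*a^{-1/2}$ for the increments. This gives
\[
|\mathcal K(a)|\le2(4n+1)\,e^{C\sqrt a\,n}s_*^{-m}.
\]
The claim follows, since $m\log(1/s_*)=o(n)$.
\end{proof}

\begin{lemma}\label{apriori}
Let $J=\|\nabla\ell\|_1+\sum_{x\notin B}z_x^2$. There is a constant $C_1$ such that $\P(\mathcal B\cap\{J>C_1n\})\le e^{-n}$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{KR} with no frozen edges. We have $\eta_x=Ef_x$ outside $B$, so \eqref{cov} gives
\[
\ip\eta{\Gamma_f^{-1}\eta}\ge\frac{\eps^2}2\sum_{x\notin B}z_x^2 .
\]
The error in Lemma \ref{detcov} is $o(1)(n+\sum_{x\notin B}z_x^2)$. By Lemma \ref{density}(i) and a change of variables, the density of $\ell$ on $\mathcal B$ is at most
\begin{equation}\label{crude}
\exp\Big(Cn+\frac12\sum_x\log z_x^2-c\sum_{x\notin B}z_x^2\Big).
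\end{equation}
By symmetry of $S$ and Jensen's inequality,
\[
\|\nabla\ell\|_1\le2\sum_{x,y}s_{xy}\log(1+f_y^2/f_x^2)\le4\sum_x\log(1+z_x^{-2})\le4n+4\sum_x\log_+z_x^{-2}.
\]
Also $\sum_{x\in B}\log_+z_x^2\le|B|\log(1/s_*)\le n$. Hence \eqref{crude} is at most $e^{Cn-cJ}$.

Taking integer parts, the set of $\ell$ with $J\le an$ and $|\max_x\ell_x|\le n$ has volume at most $|\mathcal K(a+2)|$. The probability in question is thus at most
\[
\sum_{a\in\Z,\,a\ge C_1}\exp\big(Cn+C\sqrt a\,n-can\big),
\]
which is at most $e^{-n}$ for large $C_1$.
\end{proof}

From now on, $J\le C_1n$ on $\mathcal B$.

\subsection{Fixing the scales}\label{scales}
Put
\[
K=\log(1/\delta),\qquad\Lambda=\log K,\qquad\alpha=C_1/\Lambda .
\]
We write $C_K$ for any bound of the form $CK^C$. Since $K\le\log d$, we have $C_Kd^{-c}\to0$ for each fixed $c>0$.

For $w$ uniform in $[0,1]$, the vector $k_x=\lfloor\ell_x/\Lambda+w\rfloor$ satisfies $\E_w\|\nabla k\|_1=\|\nabla\ell\|_1/\Lambda$. So on $\mathcal B$, some choice of $w$ gives $k\in\mathcal K(\alpha)$. By Lemma \ref{count}, $|\mathcal K(\alpha)|=e^{o(n)}$. We may therefore fix a deterministic $k\in\mathcal K(\alpha)$ and shrink $\mathcal B$ so that
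\begin{equation}\label{cell}
\sigma_x/K\le f_x^2\le K\sigma_x\quad\text{for all }x,\qquad\text{where }\sigma_x:=K^{k_x}.
\end{equation}

Define the exceptional set
\[
X=B\cup\Big\{x:\sum_{y:\,k_y\ne k_x}s_{xy}>\sqrt\alpha\Big\}.
\]
Then $|X|\le(\delta+\sqrt\alpha)n$, and so $|X|\log\Lambda=o(n)$.

An edge leading to a much larger scale can dominate the equation at its lower end, and then it cannot be treated as Gaussian. We therefore freeze the edge $xy$ if
\[
x\notin X\qquad\text{and}\qquad\sigma_y>d^{1/10}\sigma_x ,
\]
and we call $x$ its \emph{lower} endpoint. Edges with $k_x=k_y$ are free. Hence, for $x\notin X$ and on $\mathcal B$,
\begin{equation}\label{regular}
\sum_ys'_{xy}=1+o(1),\qquad\theta'_x\ge\frac{\sigma_x}{2K},\qquad f_y^2\le Kd^{1/10}\sigma_x\ \text{ if }s'_{xy}>0 .
\end{equation}

Write
\[
(H^\circ f)_x=h_x^++h_x^-,\qquad\theta_x=\theta'_x+\theta_x^++\theta_x^- .
\]
The superscript $+$ collects the frozen edges with lower endpoint $x$, and $-$ collects those with upper endpoint $x$. On $\mathcal B$,
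\begin{equation}\label{down}
\theta_x^-\le2Kd^{-1/10}\sigma_x\le2K^2d^{-1/10}f_x^2 .
\end{equation}

\begin{lemma}\label{prep}
After shrinking $\mathcal B$ once more, the following hold uniformly on $\mathcal B$.
\begin{enumerate}
\item[(i)] We have $\sum_{x\in X}\log_+(z'_x)^2=o(n)$.
\item[(ii)] For every $t\in\R^A$ that vanishes on $X$ and satisfies $|t_x|\le C_K\sigma_x^{-1/2}$,
\[
\log p_f(\eta)\le-\frac12\sum_x\log(2\pi\theta'_x)-\ip t{Ef-h^+}+\frac12\ip t{\Gamma_ft}+o(n).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X_0$ consist of $B$ and the $x\in X$ with $z_x^2>d^{1/10}/(4K^2)$. Since $J\le C_1n$ and $\log(1/s_*)\le d^{1/20}$, we have $|X_0|\log(1/s_*)=o(n)$. For $x\in X\setminus X_0$ we have $\theta_x^+=0$, so \eqref{down} gives $(z'_x)^2\le2z_x^2$. Therefore
\[
\sum_{x\in X}\log_+(z'_x)^2\le|X_0|\log(1/s_*)+2\sum_{x\in X\setminus B}|z_x|\le o(n)+2\sqrt{C_1n|X|}=o(n).
\]
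This proves (i).

Together with \eqref{regular}, the same bounds show that $(z'_x)^2\le d^{1/3}$ outside $X_0$. Lemma \ref{detcov} gives
\[
\tr M^2=o(n),\qquad\log\det\Gamma_f\ge\sum_x\log\theta'_x-o(n).
\]
Consider the vectors $w$ that vanish on $X$ and for which $\sqrt{\theta'}\,w$ is orthogonal to the eigenvectors of $M$ with eigenvalue below $-1/2$. They form a subspace of codimension at most $|X|+4\tr M^2=o(n)$. For such $w$ and any free edge $xy$, \eqref{regular} gives
\[
\ip w{a_{xy}}^2\le2s_{xy}(w_x^2f_y^2+w_y^2f_x^2)\le C_Kd^{-9/10}\sum_{x'}w_{x'}^2\theta'_{x'}\le C_Kd^{-9/10}\ip w{\Gamma_fw}.
\]
Similarly, $|\ip t{a_e}|\le C_Kd^{-9/20}$ and $\ip t{\Gamma_ft}\le C_Kd^{1/10}n$. So Lemma \ref{density}(ii) applies with $\beta=o(1)$, and $t_*\ip t{\Gamma_ft}=o(n)$.

Outside $X$ we have $\eta=Ef-h^+-h^-$. It remains to show that $\ip t{h^-}=o(n)$. For $w,w'\in\{\pm1\}^A$, consider
\[
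\sum w_yw'_x\sqrt{\sigma_x/\sigma_y}\,H_{xy},
\]
summed over the frozen edges with lower endpoint $x$ and upper endpoint $y$. This sum is sub-Gaussian with variance proxy $Cd^{-1/10}n$. By a union bound, outside an event of probability $e^{-n}$, all $4^n$ such sums are at most $Cd^{-1/20}n$ in absolute value. Remove that event from $\mathcal B$. By bilinearity the bound extends to $w,w'\in[-1,1]^A$. Hence $|\ip t{h^-}|\le C_Kd^{-1/20}n$.
\end{proof}

\subsection{The entropy inequality}
The event $\mathcal B$ is now final. Let $\Q$ be the law of $(f,\xi^\circ)$ conditioned on $\mathcal B$. For the rest of this section, $\E$ denotes expectation under $\Q$.

We first show that a small sample of the entries of $f$ determines $\theta'$. Let $U$ contain each site independently with probability $d^{-1/2}$, and put
\[
\hat\theta_x=\max\Big\{d^{1/2}\sum_{y\in U}s'_{xy}f_y^2,\ \frac{\sigma_x}{2K}\Big\}.
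\]
For fixed $f$ and $x\notin X$, the first entry of the maximum has mean $\theta'_x$. By \eqref{regular}, its variance is at most $2K^2d^{-3/10}\sigma_x^2$, and taking the maximum can only bring it closer to $\theta'_x$. We may therefore fix a deterministic $U$ such that
\begin{equation}\label{sample}
|U|\le Cd^{-1/2}n,\qquad\E\sum_{x\notin X}\frac{|\hat\theta_x-\theta'_x|}{\sigma_x}\le C_Kd^{-3/20}n .
\end{equation}
Let $R=A\setminus(X\cup U)$ and $m_x=\sum_{y\in R}s'_{xy}$. By \eqref{regular},
\begin{equation}\label{rows}
|R|=n-o(n),\qquad m_x\le1+d^{-\tau},\qquad\sum_{x\in R}|1-m_x|=o(n).
\end{equation}

Let $\xi_{[x]}$ be the family of frozen variables with lower endpoint $x$. We reveal $(f,\xi^\circ)$ in the following order. First we reveal $f_x$ and $\xi_{[x]}$ for all $x\notin R$. Then we go through $R$ in a fixed order along which $\sigma_x$ is nonincreasing. At each $x\in R$ we reveal $\xi_{[x]}$, and then $f_x$.

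Let $\cF_x^-$ be the information available just before $\xi_{[x]}$ is revealed, and $\cF_x$ that available just before $f_x$ is revealed. Then $\hat\theta_x$ and $\theta_x^+$ are $\cF_x^-$-measurable, and $h_x^+$ is $\cF_x$-measurable. A family $(g_x)_{x\in R}$, extended by zero, is \emph{predictable} if each $g_x$ is $\cF_x$-measurable. For $x\in R$, define
\[
\mu_x=\E[f_x|\cF_x],\qquad\rho_x=\E[f_x^2|\cF_x],\qquad v_x=\rho_x-\mu_x^2,\qquad r_x=\hat\theta_x/v_x .
\]
By \eqref{cell}, we have $\sigma_x/K\le\rho_x\le K\sigma_x$ and $r_x\ge1/(2K^2)$. Define also
\[
\mathcal G_x=\E\,D\big(\mathrm{Law}(f_x|\cF_x)\,\big\|\,\mathcal N(\mu_x,v_x)\big),\qquad
\mathcal D_x=\E\,D\big(\mathrm{Law}(\xi_{[x]}|\cF_x^-)\,\big\|\,\P_{\xi_{[x]}}\big),
\]
where $\P_{\xi_{[x]}}$ is the original, unconditioned law.

\begin{lemma}\label{entropy}
Let $t$ be a measurable function of $(f,\xi^\circ)$, supported on $R$, with $|t_x|\le C_K\sigma_x^{-1/2}$. Then
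\[
\sum_{x\in R}\Big(\mathcal G_x+\mathcal D_x+\frac12\E\log r_x-\frac{E^2}4\Big)+\E\Big[\ip t{Ef-h^+}-\frac12\ip t{\Gamma_ft}\Big]\le o(n).
\]
\end{lemma}

\begin{proof}
Let $q$ be the density of $\Q$ with respect to the reference measure of Lemma \ref{KR}. Then $q\le D_0p_f(\eta)/\P(\mathcal B)$. By \eqref{D0} and Lemma \ref{prep}(ii),
\begin{equation}\label{upper}
\E\log q\le\frac{E^2}4n-\frac12\sum_x\E\log(2\pi e\theta'_x)-\E\Big[\ip t{Ef-h^+}-\frac12\ip t{\Gamma_ft}\Big]+o(n).
\end{equation}

The density $q$ is bounded, and $f$ is confined to the bounded set \eqref{cell}. So all the entropies below are finite. The chain rule, subadditivity of entropy, and nonnegativity of relative entropy give
\begin{equation}\label{lower}
\E\log q\ge-\sum_{x\notin R}h(f_x)+\sum_{x\in R}\Big(\mathcal D_x+\mathcal G_x-\frac12\E\log(2\pi ev_x)\Big).
\end{equation}

Since $\log|f_x|$ lies in an interval of length $\Lambda$, we have $h(f_x)\le\E\log|f_x|+\log(2\Lambda)$. Therefore
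\[
\sum_{x\notin R}\Big(h(f_x)-\frac12\E\log(2\pi e\theta'_x)\Big)\le|X\cup U|\log(2\Lambda)+\frac12\E\sum_{x\in X\cup U}\log_+(z'_x)^2=o(n).
\]
Here we used Lemma \ref{prep}(i) on $X$, and $(z'_x)^2\le2K^2$ on $U\setminus X$. On $R$, \eqref{sample} allows us to replace $\log\theta'_x$ by $\log\hat\theta_x$ at total cost $o(n)$. Comparing \eqref{upper} with \eqref{lower} finishes the proof.
\end{proof}

\subsection{The test vector}
We shall use the following observation twice. Let $(Y_x)_{x\in R}$ be bounded by $C_K$, with $Y_x$ determined by $\cF_x$ and $f_x$, and put $\bar Y_x=\E[Y_x|\cF_x]$. The differences $Y_x-\bar Y_x$ are orthogonal, so $\E\|S'(Y-\bar Y)\|^2\le C_Kn/d$. Hence
\begin{equation}\label{mart}
\E\ip Y{S'Y}=\E\ip{\bar Y}{S'\bar Y}+o(n).
\end{equation}

\begin{lemma}[Ground state representation]\label{ground}
Let $g$ be predictable with $0\le g_x\le C_K$, and put $\phi=g/\rho$. Then
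\[
\E\ip g{S'g}+\frac12\E\sum_{x,y}s'_{xy}f_x^2f_y^2(\phi_x-\phi_y)^2=\E\sum_{x\in R}g_x^2r_x\frac{v_x}{\rho_x}+o(n).
\]
In particular, $\E\ip g{S'g}\le\E\sum_{x\in R}g_x^2r_x+o(n)$.
\end{lemma}

\begin{proof}
Expanding the square gives the exact identity
\[
\ip{\phi f^2}{S'(\phi f^2)}+\frac12\sum_{x,y}s'_{xy}f_x^2f_y^2(\phi_x-\phi_y)^2=\sum_x\phi_x^2f_x^2\theta'_x .
\]
On the left, apply \eqref{mart} with $Y=\phi f^2$, for which $\bar Y=g$. On the right, replace $\theta'_x$ by $\hat\theta_x$ using \eqref{sample}, and condition on $\cF_x$.
\end{proof}

Take $g=r^{-1/2}$ in Lemma \ref{ground}. Using $g_xg_y\ge1+\log g_x+\log g_y$ and \eqref{rows}, we obtain
\begin{equation}\label{jensen}
\E\sum_{x\in R}m_x\log r_x\ge-o(n).
\end{equation}

We now construct $t$. Put $b_x=b(r_x)$, where
\[
b(r)=\frac1{1+r}\quad(r\ge1),\qquad b(r)=\frac{1+r}{4r}\quad(r<1).
\]
Then $b_x\le C_K$ and $r_xb_x\le1$. Fix $\kappa\in(0,1/20]$. To detect the frozen edges, we use the event
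\[
\mathcal A_x=\Big\{\tfrac12\le r_x\le2,\quad|\mu_x|\le\kappa^2\hat\theta_x^{1/2},\quad|h_x^+|\ge\kappa\hat\theta_x^{1/2}\Big\}\in\cF_x .
\]
For $x\in R$, define
\[
\gamma_x=-\frac{\kappa\sgn(h_x^+)}{E\,\hat\theta_x^{1/2}}\,\mathbf 1(\mathcal A_x),\qquad
u_x=\frac{b_x-\gamma_x\mu_x}{v_x}(f_x-\mu_x)+\gamma_x,\qquad t_x=Eu_x .
\]
Since $b_x/v_x\le1/\hat\theta_x$, and $v_x\ge\hat\theta_x/2$ on $\mathcal A_x$, we have $|t_x|\le C_K\sigma_x^{-1/2}$. Moreover,
\[
\E[u_x|\cF_x]=\gamma_x,\qquad\E[u_xf_x|\cF_x]=b_x,\qquad\hat\theta_x\E[u_x^2|\cF_x]=r_x(b_x-\gamma_x\mu_x)^2+\hat\theta_x\gamma_x^2 .
\]
By \eqref{cov}, \eqref{sample}, and \eqref{mart} with $Y=uf$, it follows that
\begin{equation}\label{test}
\E\Big[\ip t{Ef-h^+}-\frac12\ip t{\Gamma_ft}\Big]
=\frac{E^2}2\,\E\Big[\sum_{x\in R}(2b_x-r_xb_x^2)-\ip b{S'b}\Big]+\E\sum_{x\in R}\Xi_x+o(n),
\end{equation}
where
\[
\Xi_x=-E\gamma_xh_x^+-\frac{E^2}2\big(\hat\theta_x\gamma_x^2+r_x\gamma_x^2\mu_x^2-2r_xb_x\gamma_x\mu_x\big).
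\]
By the definition of $\mathcal A_x$,
\[
\Xi_x\ge\Big(\frac{\kappa^2}2-\kappa^6-3\kappa^3\Big)\mathbf 1(\mathcal A_x)\ge\frac{\kappa^2}4\,\mathbf 1(\mathcal A_x).
\]

The bound $\ip b{S'b}\le(1+d^{-\tau})\|b\|^2$ is too weak at sites where $r_x<1$. To improve it, put $g_x=(b_x-\frac12)_+$. Since $|g_x-g_y|\le|b_x-b_y|$,
\[
\ip b{S'b}=\sum_{x\in R}m_xb_x^2-\frac12\sum_{x,y\in R}s'_{xy}(b_x-b_y)^2\le\sum_{x\in R}m_x(b_x^2-g_x^2)+\ip g{S'g}.
\]
By \eqref{rows} and Lemma \ref{ground}, the first expectation on the right of \eqref{test} is therefore at least $\E\sum_{x\in R}\chi(r_x)-o(n)$, where
\[
\chi(r)=2b(r)-(1+r)b(r)^2+(1-r)\big(b(r)-\tfrac12\big)_+^2=
\begin{cases}\dfrac1{1+r},&r\ge1,\\[2ex]\dfrac{1+4r-r^2}{8r},&r<1.\end{cases}
\]
Set
\begin{equation}\label{phi}
\varphi(r)=\log r+4\chi(r)-2=
\begin{cases}\log r-2\,\dfrac{r-1}{r+1},&r\ge1,\\[2ex]\log r+\dfrac{1-r^2}{2r},&r<1.\end{cases}
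\end{equation}
In terms of $a=|\log r|$, the two expressions are $a-2\tanh(a/2)$ and $\sinh a-a$. Thus $\varphi\ge0$, and $\varphi$ is bounded away from zero outside any neighbourhood of $1$. Lemma \ref{entropy} now reads
\begin{equation}\label{almost}
\sum_{x\in R}\Big(\mathcal G_x+\mathcal D_x+\frac{\kappa^2}4\Q(\mathcal A_x)+\frac{E^2}8\E\varphi(r_x)\Big)+\frac12\Big(1-\frac{E^2}4\Big)\E\sum_{x\in R}\log r_x\le o(n).
\end{equation}

It remains to control the last term. If $|E|>2$, it is at least $-\delta\,\E\sum_x\log_+r_x$. If $|E|\le2$, we use \eqref{jensen} and
\[
\log r_x\ge m_x\log r_x-d^{-\tau}\log_+r_x-|1-m_x|\log_+(1/r_x).
\]
By \eqref{phi}, we have $\log_+r\le\varphi(r)+2$ and $\log_+(1/r)\le\eps^2\varphi(r)/16+C$. Together with \eqref{rows}, this shows that in both cases the last term of \eqref{almost} is at least
\[
-\frac{\eps^2}{16}\,\E\sum_{x\in R}\varphi(r_x)-o(n).
\]
Since $|E|\ge\eps$, we conclude that for each fixed $\kappa$,
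\begin{equation}\label{rigid}
\sum_{x\in R}\big(\mathcal G_x+\mathcal D_x+\Q(\mathcal A_x)+\E\varphi(r_x)\big)=o(n).
\end{equation}

\subsection{Conclusion}
Independently of $(f,\xi^\circ)$, choose a pair $(x,y)\in A^2$ with probability proportional to $s_{xy}$. Each marginal is within $o(1)$ of the uniform law in total variation. With probability $1-o(1)$, both sites lie in $R$ and the edge $xy$ is free. In this subsection, arrows denote convergence in probability over both the pair and $\Q$.

By \eqref{rigid} and \eqref{sample},
\[
r_x\to1\qquad\text{and}\qquad\theta'_x/\hat\theta_x\to1 .
\]
Apply Lemma \ref{ground} with $g=r^{-1/2}$. Since $g\ge0$ and $g_x,g_y\to1$, we have $\E\ip g{S'g}\ge n-o(n)$. The right side of that lemma is $\E\sum_xv_x/\rho_x+o(n)$, and $v_x\le\rho_x$. Therefore
\begin{equation}\label{slack}
v_x/\rho_x\to1\qquad\text{and}\qquad f_x^2f_y^2(\phi_x-\phi_y)^2\to0 .
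\end{equation}
In particular, $\mu_x^2/v_x\to0$ and $\phi_x\theta'_x\to1$.

Next we show that the frozen edges do not contribute to the envelope. Since $\kappa$ in \eqref{rigid} is arbitrary, we have $h_x^+/\hat\theta_x^{1/2}\to0$. Suppose that $\xi_{[x]}$ were drawn from its original law, independently of $\cF_x^-$. On the event $\theta_x^+>0$, the variable $h_x^+/(\theta_x^+)^{1/2}$ would then have conditional density at most $C$, by Lemma \ref{density}(i) in dimension one. By Pinsker's inequality, for each site of $R$ and each $a>0$,
\[
\Q\big(\theta_x^+>0,\ |h_x^+|\le a(\theta_x^+)^{1/2}\big)\le Ca+\sqrt{\mathcal D_x}.
\]
With \eqref{rigid}, this yields $\theta_x^+/\hat\theta_x\to0$. Combining it with \eqref{down} and \eqref{regular}, we get $\theta_x/\theta'_x\to1$.

We now construct the white noise. At each site of $R$ in turn, use fresh randomness to couple the conditional law of $(f_x-\mu_x)/\sqrt{v_x}$ given $\cF_x$ maximally with a standard Gaussian $Z_x$. Each $Z_x$ is standard Gaussian given the past, so the $Z_x$ are i.i.d. Outside $R$, take further independent Gaussians. By Pinsker's inequality, the coupling fails at $x$ with probability at most $\sqrt{\mathcal G_x}$. Since $\mu_x^2/v_x\to0$ and $\theta_x/v_x\to1$, we obtain
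\[
z_x-Z_x\to0 .
\]
Hence $\E F(z)-\E F(Z)\to0$. This rules out the first two events in \eqref{bad}.

Finally, $\phi_xf_x^2-Z_x^2\to0$, so $\phi_xf_x^2$ and $\phi_yf_y^2$ are bounded away from zero in probability. By \eqref{slack},
\[
\frac{(\phi_x-\phi_y)^2}{\phi_x\phi_y}\to0 ,
\]
and therefore $\theta_x/\theta_y\to1$. Thus $\E\osc_A(\theta)\to0$, which rules out the third event. This contradiction proves Theorem \ref{green}. \qed

\section{Proof of Theorem \ref{main}}\label{sec4}

We pass from a fixed energy to eigenvectors by spectral averaging, as in \cite{SW}. Let $\delta\le(\eps\wedge1)/10$ be small enough for Theorem \ref{green} with $\eps/2$ in place of $\eps$. Put
\[
n=|A|,\qquad T=\exp\Big(\frac{\delta n}{1+|\partial A|}\Big),\qquad I=\{E:\eps\le|E|\le2+\delta\}.
\]
We may assume that $T\ge N/s_*$, since otherwise \eqref{prob} is negative. Call a vector $\psi\in\R^V$ \emph{bad} if it has a zero entry, or if $\Delta_{A,F}(\pm\psi)>\eps$ for one of the two signs. This property depends only on the line spanned by $\psi$.

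Fix $o\in V$. Let $H^{(o)}$ be the matrix $H$ with the site $o$ removed, and let $w=(H_{xo})_{x\ne o}$. Given $H^{(o)}$ and $w$, only finitely many values of $H_{oo}$ allow an eigenvector of $H$ with $\psi_o\ne0$ and eigenvalue in the spectrum of $H^{(o)}$. Almost surely this happens for no $o$, and in particular the spectrum of $H$ is simple.

A unit eigenvector with $\psi_o\ne0$ and eigenvalue $\lambda$ is then proportional to
\[
\Psi_\lambda=\mathbf 1_o-(H^{(o)}-\lambda)^{-1}w ,
\]
and $H_{oo}=\lambda+\ip w{(H^{(o)}-\lambda)^{-1}w}$. The derivative of the last expression in $\lambda$ is $\|\Psi_\lambda\|^2=\psi_o^{-2}$. The density of $H_{oo}$ is at most $Cs_*^{-1/2}$, and $\Psi_E$ is proportional to $(H-E)^{-1}\mathbf 1_o$. Changing variables from $H_{oo}$ to $\lambda$, we obtain
\begin{equation}\label{average}
\E\sum_{\psi:\,\lambda\in I}\psi_o^2\,\mathbf 1(\psi\text{ is bad})\le Cs_*^{-1/2}\int_I\P\big((H-E)^{-1}\mathbf 1_o\text{ is bad}\big)\,\dd E ,
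\end{equation}
where the sum runs over an orthonormal eigenbasis.

Fix $E\in I$. Since $V$ is connected, every cofactor of $H-E$ is a nonzero polynomial in the entries. So almost surely $(H-E)^{-1}\mathbf 1_o$ has no zero entry. Condition on all entries of $H$ outside $A\times A$. By the Schur complement formula, the restriction of $(H-E)^{-1}\mathbf 1_o$ to $A$ is proportional to
\[
f=(H_A+\Sigma-E)^{-1}j,\qquad\Sigma=-H_{AA^c}(H_{A^c}-E)^{-1}H_{A^cA}.
\]
Here $j=\mathbf 1_o$ if $o\in A$. Otherwise, $j$ is a unit vector proportional to $H_{AA^c}(H_{A^c}-E)^{-1}\mathbf 1_o$.

Both $\Sigma$ and $j$ are supported on $B=\partial A\cup(\{o\}\cap A)$, and $|B|\log T\le\delta n$. We also have $\|f\|\le\|(H-E)^{-1}\|$. Restricting a vector to $A$ changes its envelope on $A$ only at the sites of $\partial A$. It therefore changes $\Delta_{A,F}$ by at most $5|B|/n\le\eps/2$. Applying Theorem \ref{green} to $j$ and $-j$, we get
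\[
\P\big((H-E)^{-1}\mathbf 1_o\text{ is bad}\big)\le2e^{-\delta n}+\P\big(\|(H-E)^{-1}\|>T\big)+\P(\|\Sigma\|>T).
\]

The set of energies within distance $a$ of the spectrum of $H$, or of $H_{A^c}$, has measure at most $2Na$. Moreover, $\|\Sigma\|\le\tr H^2\cdot\|(H_{A^c}-E)^{-1}\|$ and $\E\tr H^2\le CN$. Thus the integral in \eqref{average} is at most $CN^2/T$. Summing over $o$, the expected number of bad eigenvectors with eigenvalue in $I$ is at most
\[
CN^3s_*^{-1/2}/T\le(N/s_*)^4/T .
\]
This proves \eqref{prob}.

If $A=V$, then $\partial A=\emptyset$. Since $N\ge d/2$ and $\log(1/s_*)\le d^{1/20}$, we have $(N/s_*)^4\le e^{\delta N/2}$ once $d_0$ is large. This proves the last assertion. \qed

\section{Applications of Theorem \ref{main}}\label{sec5}

\subsection{Proof of Corollary \ref{cor:edge}}
We use the following bound from \cite[Section 4]{LvHY}; see also \cite{BBK}. Let $Y$ be a symmetric $N\times N$ matrix with independent centered entries bounded by $a$, and suppose that $\max_x\sum_y\E Y_{xy}^2\le\sigma^2$. Then for $\kappa\in(0,1]$ and $t\ge0$,
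\[
\P\big(\|Y\|\ge2(1+\kappa)\sigma+t\big)\le N\exp\big(-t^2/(C_\kappa a^2)\big).
\]
Truncate the $\xi_{xy}$ at $C\sqrt{\log N}$ and recenter them. With probability $1-o(1)$, this changes $H$ by $o(1)$ in norm. The bound applies with $a^2=C(\log N)/d$, and gives $\|H\|\le2+o(1)$ in probability. By the semicircle law, the largest eigenvalue then tends to $2$.

Theorem \ref{main} with $A=V$ now gives $\osc_V(\theta)\to0$. Since an observable has oscillation at most $1$, it also gives
\[
\sup_F|\E F(z)-\E F(Z)|\to0 ,
\]
where the supremum is over all observables. These are exactly the $1$-Lipschitz functions for the metric $N^{-1}\sum_x1\wedge|z_x-z'_x|$. The coupling exists by Kantorovich--Rubinstein duality. The same argument applies to any other choice of eigenvector allowed in the statement. \qed

\subsection{Proof of Corollary \ref{cor:exp}}
Let $\sigma^2$ be a median of $(\theta_x)_{x\in V}$, and put $\phi_x^\pm=1\wedge(\log(\theta_x/\sigma^2))_\pm$. Each of $\phi^\pm$ vanishes on at least half of the sites, so its squared norm is at most twice that of its centered version. The spectral gap gives
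\[
\|\phi^\pm\|^2\le N\osc_V(\theta)/\gamma .
\]
Apply Theorem \ref{main} with a parameter $\eps'\le\eps$, both to $F$ and to the observable $N^{-1}\sum_x1\wedge(|z_x|-L)_+$. On the resulting event,
\[
\frac1N\sum_x1\wedge\Big|\frac{\psi_x}\sigma-z_x\Big|\le\P(|\mathcal N(0,1)|>L)+\eps'+C(L+1)\sqrt{\eps'/\gamma}.
\]
Choose $L$ large and then $\eps'$ small. \qed

\subsection{Proof of Corollary \ref{cor:band}}
Here $d=(2W+1)^\nu$, $s_*=1/d$ and $N=L^\nu$. A cube $A$ of side $l$ is connected, and satisfies $1+|\partial A|\le4\nu W|A|/l$. For $l\ge CW\log L$, the failure probability in \eqref{prob} is at most $L^{8\nu-C\delta/(4\nu)}$.

The empirical distribution function is determined to accuracy $\eps$ by $O_\eps(1)$ observables $|A|^{-1}\sum_x\phi(z_x)$, each known to an accuracy depending only on $\eps$. There are at most $L^{\nu+1}$ cubes. A union bound with $C$ large completes the proof. \qed

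\end{document}
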